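\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,esint}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\st}{\mathfrak{t}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dvg}{div}

\begin{document}
\title[Local dissipation up to the Onsager exponent]{Locally dissipative solutions to randomly forced 3D Euler equations up to the Onsager exponent}
\author{Claude}
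\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\alpha<1/3$ we construct probabilistically strong solutions of the three-dimensional Euler equations with additive noise that are continuous in time, $\alpha$-H\"older in space, and satisfy the local energy balance with a prescribed dissipation rate up to an arbitrarily large stopping time. The range of exponents is optimal up to the endpoint. The best previous range was $\alpha<1/7$, even without noise, so the result includes the strong Onsager conjecture in H\"older spaces. We also obtain distinct strictly dissipative ergodic measures of the same regularity for a steady smooth force.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns H\"older continuous solutions, on $\T^3:=\R^3/2\pi\Z^3$, of the stochastic Euler equations
\begin{equation}\label{SE}\tag{SE}
du+\dvg(u\otimes u)\,dt+\nabla p\,dt=Q^{1/2}dW,\qquad \dvg u=0,
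\end{equation}
that lose kinetic energy at a given rate $E'(t)$ at every point:
\begin{equation}\label{LEE}\tag{LEE}
\tfrac12d|u|^2+\dvg\big((\tfrac12|u|^2+p)u\big)dt-\mathfrak q\,dt-u\cdot Q^{1/2}dW=-E'dt .
\end{equation}
Here $\mathfrak q:=\frac12\sum_k|Q^{1/2}f_k|^2$ for an orthonormal basis $\{f_k\}$ of solenoidal fields. The differentials are It\^o differentials, and both equations are tested against smooth functions of $x$. If $E'\ge0$, then \eqref{LEE} gives the \emph{local energy inequality}. This is a natural admissibility condition, because it passes to strong $L^3$ limits of suitable Navier--Stokes solutions \cite{DR}.

For $Q=0$, energy is conserved above the H\"older exponent $1/3$ \cite{CET,DR}, and the total energy can decrease below it \cite{Is18,BDSV}. The \emph{strong Onsager conjecture} asserts that $1/3$ remains the threshold when the local energy inequality is imposed. Bounded solutions obeying this inequality were found by De Lellis and Sz\'ekelyhidi \cite{DLS}, and H\"older continuous ones by Isett \cite{Is22}. De Lellis and Kwon \cite{DLK} reached every exponent below $1/7$. Giri, Kwon and Novack \cite{GKN} reached $1/3$ in the $L^3$-based Besov scale, using intermittent solutions. To our knowledge $1/7$ has remained the record in H\"older spaces; see the recent account in \cite{MQ}.

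For $Q\ne0$, non-uniqueness by convex integration goes back to Hofmanov\'a, Zhu and Zhu \cite{HZZ}. L\"u, L\"u and Zhu \cite{LLZ} obtained all exponents below $1/3$ with a pathwise inequality for the \emph{total} energy. Chen and Zhong \cite{CZ} treated certain rougher noises below $1/5$, with an inequality for the expected total energy. The work closest to ours is by Pappalettera and Triggiano \cite{PT}, who constructed solutions of \eqref{SE}--\eqref{LEE} for $\alpha<1/7$. We extend their main theorem to the whole subcritical range.

\begin{thm}\label{thm:main}
Let $(\Omega,\mathbb F,\{\mathbb F_t\},\mathbb P)$ satisfy the usual conditions and carry a divergence-free, zero-mean Wiener process $Q^{1/2}W$ with values in $H^k(\T^3)$, $k>9/2$. Let $T>0$, $\varkappa\in(0,1)$, $\alpha\in(0,1/3)$, and let $E:[0,\infty)\to\R$ be locally Lipschitz. There exist a stopping time $\st$ with $\mathbb P\{\st\ge T\}\ge\varkappa$ and adapted processes
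\[
u\in C([0,\infty),C^\alpha(\T^3,\R^3)),\qquad p\in C([0,\infty),C^{2\alpha}(\T^3,\R))
\]
that almost surely solve \eqref{SE} on $[0,\infty)$ and \eqref{LEE} on $[0,\st]$. Moreover, there are two such solutions with the same deterministic initial datum and different laws on $[0,T]$.
\end{thm}

Unlike in \cite{PT}, the smoothness required of the noise does not depend on $\alpha$, and uniqueness fails while \eqref{LEE} holds. For $\alpha>1/3$ the energy balance holds with no dissipation, under a moment condition \cite[Theorem 1.3]{LLZ}, so the range cannot be enlarged except possibly at the endpoint. We make no claim at $\alpha=1/3$, nor about the energy after $\st$. The case $Q=0$ is the strong Onsager conjecture in H\"older spaces.

\begin{cor}\label{cor}
For every $\alpha<1/3$, $T>0$ and Lipschitz $E$, the unforced Euler equations have a weak solution $u\in C^\alpha([0,T]\times\T^3)$ with $\partial_t\frac{|u|^2}2+\dvg\big((\frac{|u|^2}2+p)u\big)=-E'$.
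\end{cor}

Our second theorem extends \cite[Theorem 1.2]{PT} to the same range, with a deterministic steady force.

\begin{thm}\label{thm:erg}
Let $\alpha<1/3$ and $g:=\sin(x_2)e_1$. The Euler equations with force $g$ have two solutions $u^1,u^2\in C(\R,C^\alpha(\T^3,\R^3))$, $2\pi$-periodic in time and not steady, such that
\[
\partial_t\tfrac{|u^i|^2}2+\dvg\big((\tfrac{|u^i|^2}2+p^i)u^i\big)-u^i\cdot g=-d_i
\]
for constants $0<d_1<d_2$. Shifting time by a uniform random variable in $[0,2\pi]$ gives two distinct shift-ergodic laws, under each of which $u(t)$ has positive variance.
\end{thm}

We use convex integration for the relaxed system of \cite{Is22,DLK}, whose errors are a Reynolds stress and an energy current. What is new is the perturbation. In \cite{DLK,PT} it consists of pipes that are switched on and off, and their energy must be carried by the next current. We use one shear wave at a time and never switch it off. Its polarization is turned by a stress that does no work on it. Its wave vector is changed by rearranging one family of stripes into another in an area-preserving way, and the corresponding stress does no work either. This rearrangement must change the topology of the level sets, and we obtain it from a branched cover (Lemma \ref{lem:stripes}). A single wave produces only a rank-one stress, so the old errors are cancelled on average in time.

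Several tools are borrowed. Cancellation on average in time is due to Cheskidov and Luo \cite{CL}, and was used at the Onsager exponent by Giri and Radu \cite{GR}; see also \cite{GS}. Finding amplitudes by a finite iteration is in the spirit of K\"all\'en \cite{Ka}. Transported phases and the parametrix for the divergence come from \cite{Is17}. Singular incompressible flows that disconnect sets appear in \cite{ACM}. We mollify the noise in time as in \cite{LLZ,PT}, and integrate its increments by parts as in \cite{LLZ}.

Section \ref{sec:prelim} states two iterative propositions and derives the theorems from them. Sections \ref{sec:vel}, \ref{sec:stress} and \ref{sec:current} construct the new velocity, stress and current. Section \ref{sec:noise} updates the noise. The Appendix proves the rules of calculus used throughout.

\section{Preliminaries and main iterative propositions}\label{sec:prelim}

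\subsection{Notation}
We write $\|\cdot\|_\gamma$ for the spatial $C^\gamma$ norm if $\gamma\ge0$, and for the $B^\gamma_{\infty,\infty}$ norm if $-1<\gamma<0$. We set $\|F\|_{-1}:=\inf\{\|F_0\|_0+\|F_1\|_0:F=F_0+\dvg F_1\}$. All norms include a supremum over the other variables. Further, $(\dvg M)_i=\partial_jM_{ij}$, $M^\circ$ is the traceless part of $M$, and $D_u:=\partial_t+u\cdot\nabla$. The operator $\Delta^{-1}$ acts on $F-\fint F$. The symmetric matrix
\[
\mathcal RF:=\nabla\Delta^{-1}F+(\nabla\Delta^{-1}F)^T-(\dvg\Delta^{-1}F)\Id
\]
has divergence $F-\fint F$. A function is \emph{Gevrey} if $|\nabla^mF|\le C^{m+1}m!^2$ for all $m$. All cutoffs and mollifiers are Gevrey. We recall from \cite{CDR} that
\begin{equation}\label{press}
\|\Delta^{-1}\dvg\dvg(v\otimes v)\|_{2\gamma}\le C_\gamma\|v\|_\gamma^2\qquad\text{if }\dvg v=0,\quad 0<\gamma<1/2 .
\end{equation}

\subsection{Preparation of the convex integration scheme}
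Fix $\omega\in(0,1/100)$ with $\alpha<1/3-10\omega$. Put $\beta:=1/3-8\omega$ and $b:=1+\omega$. For large $\lambda_0$ and $q\ge0$ define
\begin{gather*}
\lambda_q:=\lambda_0^{b^q},\qquad \mu_q:=\lambda_q^{1-\beta},\qquad a_q:=\lambda_{q+1}^{-\beta},\qquad \iota_q:=\mu_q^{-1/b},\\
N_q:=\lambda_{q+1}/\lambda_q=\lambda_q^\omega,\qquad \sigma_q:=N_q^{-\omega},\qquad \Xi_q:=N_q^{\beta/2}.
\end{gather*}
One checks that
\begin{equation}\label{param}
3\beta b\le1-23\omega,\qquad \iota_q^{3/2-\omega}\le\lambda_q^{-1-9\omega},\qquad \sigma_q^3a_q^2\ge\lambda_q^{-2\beta-2\omega/3},\qquad\sigma_q^3a_q^3\ge\lambda_q^{-3\beta-\omega}.
\end{equation}

At step $q$, the letter $\Gamma$ denotes any quantity $C(\log\lambda_q)^C$ with $C$ independent of $q$, $\lambda_0$ and the sample point. We write $X\lessapprox Y$ for $X\le\Gamma Y$. For large $\lambda_0$, any such $\Gamma$ is smaller than any fixed positive power of $\lambda_q$.

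Given a finite family $\V$ of vector fields, we write $F=O(B)$ if
\[
|V_1\cdots V_nF|\le B\,\Gamma^{n+1}n!^2\qquad\text{for all }n\ge0\text{ and }V_1,\dots,V_n\in\V .
\]
We always have $\lambda_q^{-C}\le B\le\lambda_q^C$. We call $F$ \emph{tame} if $F=O(\lambda_q^C)$. We call $F$ \emph{negligible} if $F=O(\lambda_q^{-K})$, where $K$ can be made as large as we wish by lengthening a finite iteration. Since derivatives of all orders are controlled, no derivatives are lost in the scheme. The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:calc}
\begin{enumerate}
\item[(a)] $O(B)O(B')=O(BB')$, and $VO(B)=O(B)$ for $V\in\V$. If $VF=O(1)$ for all $V\in\V$, and $|\nabla^m\Phi|\le B\Gamma^{m+1}m!^2$ on the range of $F$, then $\Phi(F)=O(B)$.
\item[(b)] The bound $F=O(B)$ persists if $\V$ is replaced by finitely many operators $c_0+\sum_jc_jV_j$, with $V_j\in\V$ and scalar or matrix coefficients $c_j=O(1)$.
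\item[(c)] Suppose that each $V\in\V$ has an integral curve of length one starting or ending at any given point. If $F$ is tame and $\|F\|_0\lessapprox B$, then $F=O(B)$.
\item[(d)] Let $\V=\{\mu^{-1}D_u,\Lambda^{-1}\nabla\}$, with $1\le\mu,\Lambda\le\lambda_q^C$, $\dvg u=0$ and $\nabla u=O(\mu)$. Derivatives in further periodic variables, on which $u$ does not depend, may be added to $\V$. If $F$ is tame and $\|F\|_{-1}\lessapprox B$, then $\nabla\Delta^{-1}F=O(B)$. In particular $\nabla^2\Delta^{-1}$ preserves $O(B)$.
\end{enumerate}
\end{lemma}
The hypothesis of (c) holds for every family below. Thus, for tame functions, it suffices to estimate supremum norms.

\subsection{Stochastic Euler equations: induction scheme}
We work on a time interval $[-1,T_*]$ with $1\le T_*\le\lambda_0^{\beta+\omega}$. The \emph{coefficients} of the relaxed system are smooth zero-mean vector fields $z,h$ with $\dvg z=0$, and a function $E(t)$. For $u=v+z$ and $e=\frac12|v|^2+\kappa$, set
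\begin{align*}
\F_1&:=\partial_tv+\dvg(v\otimes u+p\Id+R)+v\cdot\nabla z+h,\\
\F_2&:=\partial_te+\dvg(eu+pv+Rv+\phi)+(v\otimes v+R):\nabla z+v\cdot h+E'.
\end{align*}
\begin{defn}
A \emph{subsolution} is a smooth tuple $(v,R,\kappa,\phi)$, with $\dvg v=0$, $\fint v=0$ and $R$ symmetric, such that $\F_1=\F_2=0$ for some $p$. We normalize $p$ to have zero mean.
\end{defn}
With the notation
\[
\M(u,R):=\partial_tu+\dvg(u\otimes u+R),\qquad \E(u,R,\kappa,\phi):=D_u\kappa+R:\nabla u+\dvg\phi,
\]
we have
\begin{equation}\label{galilean}
\F_1=\M(u,R)+\nabla p-(\partial_tz+z\cdot\nabla z-h),\qquad \F_2=v\cdot\F_1+\E(u,R,\kappa,\phi)+E'.
\end{equation}

Let $\V_q:=\{\mu_q^{-1}D_u,(\Xi_q\lambda_q)^{-1}\nabla\}$. A subsolution is \emph{of level $q$} if
\begin{align}
|V_1\cdots V_n(u,R,\kappa,\phi)|&\le n!^2\qquad(n\ge1,\ V_i\in\V_q),\label{I1}\\
\|\nabla u\|_0+\lambda_q^{-1}\|\nabla^2u\|_0&\le\mu_q,\label{I2}\\
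\|(R,\kappa)\|_0+\lambda_q^{-1}\|\nabla(R,\kappa)\|_0&\le\sigma_q^3a_q^2,\label{I3}\\
\|\phi\|_0+\lambda_q^{-1}\|\nabla\phi\|_0&\le\sigma_q^3a_q^3.\label{I4}
\end{align}
It is \emph{almost of level $q$} if the tuple and the coefficients are tame for $\V_q$, $\|v\|_0+\|z\|_1+\|E'\|_0\lessapprox1$, and \eqref{I2}--\eqref{I4} hold with $\lessapprox$ in place of $\le$.

\begin{prop}\label{prop:wave}
Let $\lambda_0$ be large. Given a subsolution almost of level $q$, there is a subsolution of level $q+1$ with the same coefficients, whose velocity $v'$ satisfies $\|v'-v\|_0\lessapprox a_q$ and $\|v'-v\|_{-1}\le\lambda_q^{-1}$.
\end{prop}

Now let $z$ be a rough divergence-free, zero-mean path and $E$ a Lipschitz function, both defined on $(-\infty,T_*]$, with
\begin{equation}\label{data}
\|z\|_{C^{1/2-\omega}_tC^3_x}+\|E'\|_0\le1 .
\end{equation}
Take a signed mollifier $\rho^t$ supported in $(0,1)$ with $\int t\rho^t\,dt=0$, and an even mollifier $\rho^x$ on $\R^3$. Rescale both to scale $\iota_q$, and set
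\[
z_q:=z*\rho_q^t\rho_q^x,\qquad h_q:=(z\cdot\nabla z)*\rho_q^t\rho_q^x,\qquad E_q:=E*\rho^t_q .
\]

\begin{prop}\label{prop:noise}
Let $\lambda_0$ be large. Given a subsolution of level $q$ with coefficients $(z_q,h_q,E_q)$ and $\|v\|_{\beta-\omega}\le1$, there is a subsolution almost of level $q$ with coefficients $(z_{q+1},h_{q+1},E_{q+1})$, whose velocity $v'$ satisfies $\|v'-v\|_0\le\lambda_q^{-\beta-8\omega}$.
\end{prop}

Both constructions use only operations at fixed time, time derivatives, and integrals over the past. Hence they are \emph{causal}: the output at time $t>-1$ is a measurable function of the input up to time $t$. Both end by removing small residuals with the next lemma.

\begin{lemma}\label{lem:abs}
Let $\V$ be as in Lemma \ref{lem:calc}(d). Consider a tuple with $\dvg v=0$, $\fint v=0$ and $v,z,\nabla z=O(1)$. Suppose that $\F_1,\F_2$ are tame and that
\[
\|\F_1\|_{-1}+\|\F_2-\partial_te_0\|_{-1}\lessapprox B\qquad\text{for some }e_0=O(B).
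\]
Then we obtain a subsolution by changing $R,\kappa,\phi$ by $O(B)$, and adding to $\kappa$ a function of time that is $O(BT_*)$.
\end{lemma}
\begin{proof}
We have $\fint\F_1=0$, so subtracting $S:=\mathcal R\F_1=O(B)$ from $R$ makes $\F_1$ vanish. Subtract also $e_0$ from $\kappa$. Then $\F_2$ becomes
\[
G:=\F_2-\partial_te_0-\dvg(e_0u+Sv)-S:\nabla z,
\]
which is tame with $\|G\|_{-1}\lessapprox B$. Finally subtract $\nabla\Delta^{-1}G$ from $\phi$, and $\int_{-1}^t\fint G$ from $\kappa$. The latter is tame because $\frac{d^n}{dt^n}\fint G=\fint D_u^nG$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor}]
\emph{Step 1: Initialization.} We may assume $\varkappa>1/2$ and $E(0)=0$. Let $\st$ be the minimum of $T$ and the first time $t$ at which the $C^{1/2-\omega}([0,t],C^3)$ norm of $Q^{1/2}W$ reaches $L$. Since $H^k\subset C^3$, we have $\mathbb P\{\st=T\}\ge\varkappa$ for large $L$. Let $z:=Q^{1/2}W_{\cdot\wedge\st}$, and extend $z$ and $E$ by zero to negative times.

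The problem is invariant under
\[
(u,z,p,E)(t)\mapsto(\varepsilon u,\varepsilon z,\varepsilon^2p,\varepsilon^2E)(\varepsilon t).
\]
We apply this with $\varepsilon:=\lambda_0^{-\beta-\omega/2}$ and $T_*:=T/\varepsilon$, so that \eqref{data} holds for large $\lambda_0$. Let $\chi$ be Gevrey, with $\chi=0$ on $(-\infty,0]$ and $\chi(T)=1$. For $c\in\{0,1\}$ and $g=\sin(x_2)e_1$, put $v_0:=c\,\varepsilon\chi(\varepsilon t)g$, $u_0:=v_0+z_0$, and
\begin{gather*}
R_0:=-\mathcal R(D_{u_0}v_0+v_0\cdot\nabla z_0+h_0),\\
\phi_0:=-\nabla\Delta^{-1}(R_0:\nabla u_0),\qquad \kappa_0:=-E_0-\int_{-1}^t\fint R_0:\nabla u_0 .
\end{gather*}
This is a subsolution with coefficients $(z_0,h_0,E_0)$. It satisfies $\|u_0\|_2\le C\varepsilon$, $\|(R_0,\kappa_0)\|_1\le C\varepsilon^2$ and $\|\phi_0\|_1\le C\varepsilon^3$, so \eqref{I2}--\eqref{I4} follow from \eqref{param}. Its space-time derivatives of order $m$ are bounded by $C(C/\iota_0)^mm!^2$. Since $\iota_0\mu_0$ is a positive power of $\lambda_0$, Lemma \ref{lem:calc}(b) gives \eqref{I1}.

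\emph{Step 2: Passage to the limit.} Apply Propositions \ref{prop:noise} and \ref{prop:wave} alternately. Interpolating with \eqref{I2} gives $\|v_{q+1}-v_q\|_{\beta-\omega}\le\lambda_{q+1}^{-\omega/2}$. Thus $\|v_q\|_{\beta-\omega}\le1$ persists, and $v_q\to v$ in $C_tC^{\beta-\omega}_x$. Moreover,
\begin{equation}\label{close}
\|v-v_0\|_{-1}=o(\varepsilon)\qquad\text{as }\lambda_0\to\infty .
\end{equation}
The errors $R_q,\kappa_q,\phi_q$ tend to zero uniformly, and $p_q$ converges in $C_tL^2_x$. We undo the scaling. By causality $v$ is adapted, and $u=v+z$ satisfies
\begin{gather*}
\partial_tv+\dvg(u\otimes u)+\nabla p=0,\\
\partial_t\tfrac{|v|^2}2+\dvg\big(\tfrac{|v|^2}2u+pv\big)+v\cdot(u\cdot\nabla z)=-E'.
\end{gather*}
The first identity is \eqref{SE} on $[0,\st]$. Next, $v$ is $C^1$ in time with values in $H^{-1}$, so It\^o's formula gives, on $[0,\st]$,
\[
d\big(v\cdot z+\tfrac12|z|^2\big)=u\cdot dz+\mathfrak q\,dt-z\cdot\big(\dvg(u\otimes u)+\nabla p\big)dt .
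\]
Add this to the second identity, and use $z\cdot\dvg(u\otimes u)=\dvg((u\cdot z)u)-u\cdot(u\cdot\nabla z)$. The result is \eqref{LEE}. The regularity of $p$ follows from \eqref{press} by polarization. Finally, $\|v\|_\alpha$ and $\|\partial_tv\|_{\alpha-1}$ are finite, so interpolation gives $v\in C^\alpha_{t,x}$. Taking $z=0$ proves Corollary \ref{cor}.

\emph{Step 3: Non-uniqueness.} By causality, $c=0$ and $c=1$ give the same deterministic initial datum. On $\{\st=T\}$ we have
\[
\fint g\cdot\Big(u(0)-\int_0^T\dvg(u\otimes u)\,dt\Big)=\fint g\cdot v(T),
\]
and by \eqref{close} this lies within $1/8$ of $c/2$. The left side depends only on $u|_{[0,T]}$, and $\varkappa>1/2$. Hence the two laws differ.

\emph{Step 4: Continuation.} We use the following result from \cite[Section 1.2]{LLZ}. Suppose that the noise takes values in $H^k$ with $k>5/2$, and that $0<\alpha<\bar\beta<1/3$. Then every divergence-free $C^{\bar\beta}$ datum independent of the noise launches a global probabilistically strong solution of \eqref{SE} in $C([0,\infty),C^\alpha)$. As in \cite{PT}, we apply it to $u(\st)$ and the noise $Q^{1/2}(W_{\st+\cdot}-W_\st)$, with $\bar\beta=\beta-\omega$, and concatenate the two solutions. The pressure is again controlled by \eqref{press}.
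\end{proof}

\subsection{Forced Euler equations: induction scheme}
\begin{proof}[Proof of Theorem \ref{thm:erg}]
Take $z=0$, $h=-g$ and constant $E'$. For $i\in\{1,2\}$ start from $v_0:=(i+\cos t)g$ and $R_0:=\mathcal R(g-\partial_tv_0)$. The space-time average of $-R_0:\nabla v_0$ is $i/2$. With $E'=i/2$, the formulas of Step 1 therefore give periodic $\kappa_0,\phi_0$. After rescaling by $\varepsilon$ as before, we have a subsolution of level $0$ and period $2\pi/\varepsilon$.

We iterate Proposition \ref{prop:wave} alone, with two changes that preserve periodicity. First, the time scale $\ell$ of Section \ref{sec:vel} is chosen in $[\sigma^3,2\sigma^3]$ so that $12\ell$ divides the period. Second, in Lemma \ref{lem:abs} the time average of $\fint G$ is subtracted from $E'$ instead of being integrated. This changes $E'$ by $O(\lambda_q^{-10})$ at step $q$, hence by $o(\varepsilon^3)$ in total.

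In the original scale, the limit thus has $d_i=i/2+o(1)$ and, by \eqref{close}, $\fint u^i\cdot g=(i+\cos t)/2+o(1)$. This function of time is not constant, and its mean distinguishes $i=1$ from $i=2$. The uniform measure on a periodic orbit is ergodic, so all the claims follow.
\end{proof}

\section{Construction of the velocity perturbation}\label{sec:vel}
Sections \ref{sec:vel}--\ref{sec:current} prove Proposition \ref{prop:wave}. We drop the index $q$ from $a,N,\sigma,\Xi$, and measure lengths in units of $\lambda_q^{-1}$ and times in units of $\mu_q^{-1}$. In these units $a=N^{-\beta}=\Xi^{-2}$. Put $\ell:=\sigma^3$, and choose $\lambda\in[\sigma N,2\sigma N]$ with $\lambda\lambda_q\in\Z$. Then
\begin{equation}\label{scales}
\lambda\ell\ge\Xi^4=a^{-2},\qquad \Xi\ge\sigma^{-2}.
\end{equation}

We introduce a fast time $\tau\in\R/12\Z$ and a fast space variable $s\in\T^3$, and use the family
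\[
\V:=\{D_u,\ \Xi^{-1}\nabla,\ \Xi^{-1}\partial_\tau,\ \Xi^{-1}\nabla_s\}.
\]
Write $F=O_1(B)$ if both $F$ and $\nabla F$ are $O(B)$. By Lemma \ref{lem:calc}(c) and \eqref{param}, the hypotheses become
\begin{equation}\label{hyp}
u=O(\lambda_q),\quad\nabla u=O_1(1),\quad R,\kappa=O_1(\sigma^3a^2),\quad\phi=O_1(\sigma^3a^3),\quad E'=O(a^3).
\end{equation}
The classes $O_1$ obey the product and composition rules. They are preserved by $\nabla^2\Delta^{-1}$, and by $D_u$ because $\nabla D_uF=(D_u+\nabla u^T)\nabla F$. Also, $\nabla O_1(B)=O_1(\Xi B)$.

\subsection{Rearrangement of stripes}
Fix an even $\vartheta\in C^\infty(\R/2\pi\Z)$ that is constant on $\{|x|\le1/8\}$ and on $\{1/4\le|x|\le\pi\}$, with
\[
\fint\vartheta=0,\qquad\fint\vartheta^2=1,\qquad m_*:=\fint\vartheta^3>0 .
\]
A normalized bump has these properties. We call the value of $\vartheta$ near $\pi$ its \emph{outer value}.

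\begin{lemma}\label{lem:stripes}
Let $1<\gamma<2$. There are $\theta\in C^\gamma(\T^2\times\R)$, even in $s$, and a Lipschitz vector field $r$, odd in $s$, such that
\begin{equation}\label{cell}
\partial_\tau\theta+\dvg_sr=0,\qquad r\cdot\nabla_s\theta=0,
\end{equation}
with $(\theta,r)=(\vartheta(s_1),0)$ for $\tau\le-1/20$ and $(\theta,r)=(\vartheta(s_2),0)$ for $\tau\ge1/20$.
\end{lemma}
\begin{proof}
Let $\nabla^\perp:=(-\partial_2,\partial_1)$. If $\partial_\tau\theta=\nabla K\cdot\nabla^\perp\theta$, then $r:=-K\nabla^\perp\theta$ solves \eqref{cell}. Solutions can be reversed, reparametrized in time, and concatenated. We cut the stripe, turn it, and glue it again.

\emph{Step 1: A branched cover.} Let $\mathcal C$ be a smooth convex closed curve, symmetric about both axes, that contains a vertical segment centred at $(1,0)$. Let $\mathbf c,\mathbf d:\R/\Z\to\mathcal C$ be the counterclockwise parametrizations starting at $(1,0)$ for which
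\[
\mathbf c_1\mathbf c_2'-\mathbf c_2\mathbf c_1'\qquad\text{and}\qquad\gamma\,\mathbf d_1\mathbf d_2'-(2-\gamma)\,\mathbf d_2\mathbf d_1'
\]
are constant. They exist because, by convexity and symmetry, both expressions are positive for any regular counterclockwise parametrization. Note that $\mathbf c(y+\frac12)=-\mathbf c(y)$. Define $\Pi=(X,H):\R^2\to\R^2$ by
\[
\Pi(\varrho\,\mathbf c(y)):=\big(\varrho^\gamma\mathbf d_1(2y),\ \varrho^{2-\gamma}\mathbf d_2(2y)\big),\qquad\varrho\ge0 .
\]
This map is even and induces a homeomorphism $\R^2/\pm\to\R^2$. Off the origin it is smooth, with constant Jacobian $J_0>0$. It maps the $x_1$-axis onto $\{X\ge0,\,H=0\}$, and $X=|x_1|^\gamma$ in a cone around that axis. By homogeneity, $X$ is locally $C^\gamma$ and $H\nabla^\perp X$ is Lipschitz.

\emph{Step 2: Cutting.} Use the coordinates $x=(s_1,s_2-\pi)$ in the unit disc $\mathbb D$ around $(0,\pi)$. Extend $\vartheta(x_1)$ to the plane by its outer value. As it is even and constant near the origin, it equals $f\circ\Pi$ for a smooth $f$. Put $\tau_0:=2^{-\gamma}$. Near the segment $[0,\tau_0]\times\{0\}$ we have $f(X,H)=F(X)$, where $F(X):=\vartheta(X_+^{1/\gamma})$ is smooth.

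Take $\chi\in C_c^\infty(\Pi(\mathbb D))$ equal to $1$ near this segment, and let $\Phi_\tau$ be the flow of $-\nabla^\perp(\chi H)$ in the $(X,H)$ plane. For $0\le\tau\le\tau_0$ define $\theta:=f\circ\Phi_\tau\circ\Pi$ in $\mathbb D$, and $\theta:=\vartheta(s_1)$ elsewhere. Away from $x=0$, this function is smooth and solves $\partial_\tau\theta=\nabla K\cdot\nabla^\perp\theta$, with the even function $K=J_0^{-1}(\chi H)\circ\Pi$. Near $x=0$ the flow is a translation, so
\[
\theta=F(X+\tau),\qquad r=-J_0^{-1}F'(X+\tau)\,H\nabla^\perp X .
\]
Hence $\theta\in C^\gamma$, $r$ is Lipschitz, and \eqref{cell} holds in the sense of distributions.

The axis $\{H=0\}$ is invariant under the flow, and $\Phi_{\tau_0}$ maps $\{X\ge0,\,H=0\}$ into $\{X\ge\tau_0,\,H=0\}$. Near the latter set $f$ takes the outer value. Therefore $\theta_*:=\theta(\cdot,\tau_0)$ is smooth, and it is constant near the boundary of $(-\pi,\pi)^2$. It is also constant near $s=0$.

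\emph{Step 3: Turning.} Let $\mathcal O$ be the rotation by $\pi/2$, and let $K_0:=\cos(s_1/2)\cos(s_2/2)$ on $(-\pi,\pi)^2$. Each level set $\{K_0=c\}$, $0<c<1$, is a periodic orbit of $\nabla^\perp K_0$, whose period $\mathsf p(c)$ is smooth in $c$. By symmetry, $\mathcal O$ acts on it as a shift by a quarter of the period, with a sign independent of $c$.

Let $K:=G(K_0)$, where $G$ is constant near $0$ and near $1$, and $G'=\mathsf p$ on an interval containing $K_0(\operatorname{supp}\nabla\theta_*)$. With the right sign, the flow of $\pm\nabla^\perp K$ carries $\theta_*$ to $\theta_*\circ\mathcal O$ in time $1/4$. Finally, the path of Step 2, composed with $\mathcal O$ and reversed, leads from $\theta_*\circ\mathcal O$ to $\vartheta(s_2)$.
\end{proof}

Spatial indices are read modulo $3$. We call $j$ \emph{active} at $\tau$ if $\tau\in W_j:=(j-\frac18,j+\frac98)+3\Z$. We call a function \emph{admissible} if, for each $j$, it is independent of $s_j$ when $\tau\notin[j-\frac1{10},j+\frac{11}{10}]+3\Z$. Thus only active indices contribute when $\nabla_s$ falls on an admissible function. We denote averages in $s$ and $\tau$ by $\av{\cdot}_s$ and $\av{\cdot}_\tau$.

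\begin{lemma}\label{lem:profile}
There are admissible functions $\theta(\tau,s)$, even in $s$, and $r(\tau,s)\in\R^3$, odd in $s$, with $r_j=0$ for inactive $j$, such that
\begin{gather*}
\av\theta_s=0,\qquad\av{\theta^2}_s=1,\qquad m_3:=\av{\theta^3}_s=m_*+O(\Xi^{-1}),\qquad\partial_\tau\theta+\dvg_sr=0,\\
\theta,\nabla_s\theta,r,\nabla_sr=O(1),\qquad\nabla_s^2\theta=O(\sigma^{-1}),\qquad r\cdot\nabla_s\theta=O(a/\sigma).
\end{gather*}
\end{lemma}
\begin{proof}
Take $\gamma=2-\omega$. Near each integer $\tau=j$, use Lemma \ref{lem:stripes} to pass from $\vartheta(s_{j-1})$ to $\vartheta(s_j)$. This gives a periodic solution $(\theta^0,r^0)$ of \eqref{cell}. For every $G\in C^2$ we have $\partial_\tau G(\theta^0)+\dvg_s(G'(\theta^0)r^0)=0$, so the moments of $\theta^0$ are those of $\vartheta$.

Let $(\theta^1,r^1)$ be the mollification in $(\tau,s)$ at scale $\Xi^{-1}$, with an even kernel. Then $\nabla_s^2\theta^1=O(\Xi^\omega)$. Since $r^0\cdot\nabla_s\theta^0=0$, with $r^0$ Lipschitz and $\nabla_s\theta^0\in C^{1-\omega}$, the commutator estimate of \cite{CET} gives $r^1\cdot\nabla_s\theta^1=O(\Xi^{\omega-2})$. Note that $\Xi^\omega\le\sigma^{-1}$.

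The function $c(\tau):=\av{(\theta^1)^2}_s^{1/2}$ satisfies $c=1+O(\Xi^{-1})$ and $cc'=\av{r^1\cdot\nabla_s\theta^1}_s=O(a/\sigma)$. Take $\theta:=\theta^1/c$ and $r:=r^1/c+c'c^{-2}\nabla_s\Delta_s^{-1}\theta^1$.
\end{proof}

\subsection{Polarizations}
Let $\mathcal S_0$ be the space of symmetric traceless $3\times3$ matrices.
\begin{lemma}\label{lem:dir}
There is a Gevrey map $\nu(\tau,P)$ with values in the unit sphere, defined for $P$ near $0$ in $\mathcal S_0\times\R^3$, such that $\nu_j=0$ for $\tau\in W_j$, and $M(P):=\av{((\nu\otimes\nu)^\circ,\nu)}_\tau$ satisfies $M(0)=0$ and $\nabla M(0)=\Id$.
\end{lemma}
\begin{proof}
Let $\epsilon_j=1$ for $j\equiv0,1\pmod4$, and $\epsilon_j=-1$ otherwise. Let $\varsigma$ be Gevrey, equal to $0$ on $[0,\frac18]$ and to $\pi/2$ on $[\frac78,1]$. Let $\chi\ge0$ be a nonzero cutoff supported where $0<\varsigma<\pi/4$. For $P\in\R^{12}$ and $\tau\in[j,j+1]$, $j\in\Z/12\Z$, set
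\[
\nu:=\epsilon_j\cos\varsigma_j\,e_{j+1}+\epsilon_{j+1}\sin\varsigma_j\,e_{j+2},\qquad\varsigma_j:=(\varsigma+P_j\chi)(\tau-j).
\]
These pieces match, and $\nu_j=0$ on $W_j$. In each residue class of $j$ modulo $3$, the pair $(\epsilon_j,\epsilon_{j+1})$ takes each of its four values once. By this and cyclic symmetry, $M(0)=0$. Moreover, $12\,\partial_{P_j}M(0)$ is the integral against $\chi$ of the pair formed by
\begin{gather*}
\sin2\varsigma\,(e_{j+2}\otimes e_{j+2}-e_{j+1}\otimes e_{j+1})+\epsilon_j\epsilon_{j+1}\cos2\varsigma\,(e_{j+1}\otimes e_{j+2}+e_{j+2}\otimes e_{j+1})\\
\text{and}\qquad-\epsilon_j\sin\varsigma\,e_{j+1}+\epsilon_{j+1}\cos\varsigma\,e_{j+2}.
\end{gather*}
The four sign patterns separate the four terms, and each term has a nonzero integral. Hence $\nabla M(0)$ is onto $\mathcal S_0\times\R^3$. Compose with a linear right inverse.
\end{proof}

\subsection{Choice of the amplitude and of the phases}
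We will eventually substitute $\tau=t/\ell$ and $s=\lambda\xi$, for phases $\xi(t,x,\tau)$ to be chosen. Accordingly, the \emph{total derivatives} are
\[
\partial_t^\sharp:=\partial_t+\ell^{-1}\partial_\tau+\lambda\sum_j(\partial_t\xi_j+\ell^{-1}\partial_\tau\xi_j)\partial_{s_j},\qquad\nabla^\sharp:=\nabla+\lambda\sum_j\nabla\xi_j\,\partial_{s_j}.
\]
The expressions $\M$ and $\E$ are always computed with total derivatives. These commute with $\av\cdot_s$, and also with $\av\cdot_\tau$ on functions independent of $s$. The next identity is used once for each average.

\begin{lemma}\label{lem:avg}
Let $\av\cdot$ be one of these averages and $\{F\}:=F-\av F$. Let $U,w$ be divergence-free, with $U=\av U$ and $\av w=0$, and let $R'$ be symmetric. With all derivatives total, set
\[
\mathsf e:=\{D_Uw+w\cdot\nabla U+\dvg(w\otimes w+R')+\nabla\pi\},\qquad R'':=\av{R'+w\otimes w}.
\]
Then $\M(U+w,R')+\nabla\{\pi\}=\M(U,R'')+\mathsf e$, and
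\[
\av{\E(U+w,R',\kappa',\phi')}=\E\Big(U,R'',\av{\kappa'+\tfrac12|w|^2},\av{\phi'+(\kappa'+\tfrac12|w|^2+\pi)w+R'w}\Big)-\av{w\cdot\mathsf e}.
\]
\end{lemma}
\begin{proof}
The first identity is immediate. For the second, add the identities
\begin{align*}
\av{w\cdot\mathsf e}&=D_U\av{\tfrac12|w|^2}+\av{w\otimes w}:\nabla U+\dvg\av{(\tfrac12|w|^2+\pi)w+R'w}-\av{R':\nabla w},\\
\av\E&=D_U\av{\kappa'}+\av{R'}:\nabla U+\dvg\av{\phi'+\kappa'w}+\av{R':\nabla w}.\qedhere
\end{align*}
\end{proof}

We first replace the errors by those that a single wave of amplitude $A$ can cancel.

\begin{prop}\label{prop:mean}
There are an antisymmetric matrix $Y$, phases $\xi=x+\psi$ with $\psi$ periodic, and a vector $A$, all functions of $(t,x,\tau)$, with the following properties. Put $y:=\dvg Y$, $\bar u:=u+y$, $\bar D:=D_{\bar u}+\ell^{-1}\partial_\tau$, and
\[
\bar R:=A\otimes A,\qquad\bar\kappa:=\tfrac12|A|^2,\qquad\bar\phi:=\tfrac12m_3|A|^2A .
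\]
\begin{enumerate}
\item[(i)] For $\tau\in W_j$, we have $A\cdot\nabla\xi_j=0$, and $\bar D\xi_j$ is negligible.
\item[(ii)] $\M(\bar u,\bar R)-\M(u,R)$ is negligible modulo a gradient, and $\E(\bar u,\bar R,\bar\kappa,\bar\phi)+E'$ is negligible.
\item[(iii)] $Y=O_1(a^2)$, $\nabla\psi=O_1(\sigma)$, $|A|=a(1+O_1(\sigma))$, and $A,\partial_\tau A=O_1(a)$.
\end{enumerate}
\end{prop}
\begin{proof}
All averages in this proof are in $\tau$. The unknowns are $Y$ with $\av Y=0$, a scalar $\varrho$, the field $\psi$, and a parameter $P(t,x)$. Set
\[
A:=a\sqrt{1+\varrho}\;\frac{(\nabla\xi)^{-1}\nu(\tau,P)}{|(\nabla\xi)^{-1}\nu(\tau,P)|}.
\]
Then $A\cdot\nabla\xi_j$ is a multiple of $\nu_j$, so it vanishes on $W_j$.

\emph{Step 1: The equations.} Since $Y$ is antisymmetric and $\dvg u=0$,
\[
D_uy+y\cdot\nabla u=\dvg(D_uY+\mathcal B),\qquad\mathcal B_{ik}:=Y_{jk}\partial_ju_i-Y_{ij}\partial_ju_k .
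\]
Let $Z:=\{D_uY+\mathcal B+y\otimes y+\bar R\}$ and $f:=\Delta^{-1}\dvg Z$. Define $\hat Z_{ij}:=\partial_jf_i-\partial_if_j$ and $\pi:=-\dvg f$, so that $\dvg Z+\nabla\pi=\dvg\hat Z$.

Let $\partial_\tau^{-1}$ denote the zero-mean primitive. Let
\[
\mathcal J_jF:=\sum_{i\equiv j\ (\mathrm{mod}\ 3)}\chi(\tau-i)\int_i^\tau F,
\]
where $\chi$ is a cutoff equal to $1$ on $[-\frac18,\frac98]$ and supported in $(-\frac12,\frac32)$. Both operators preserve the classes $O_1$, and $\partial_\tau\mathcal J_jF=F$ on $W_j$. Consider the system
\begin{align}
Y&=-\ell\,\partial_\tau^{-1}\hat Z,\label{fY}\\
\tfrac12a^2\varrho&=\kappa-\tfrac12\av{|y|^2}-\ell\,\partial_\tau^{-1}\{D_{\bar u}\bar\kappa+\bar R:\nabla\bar u+\dvg\bar\phi\},\label{frho}\\
\psi_j&=-\ell\,\mathcal J_j(D_{\bar u}\psi_j+\bar u_j),\label{fpsi}\\
P&=P-\Big(\frac{(\av{\bar R+y\otimes y}-R)^\circ}{a^2},\ \frac{2\big(\av{\bar\phi+(\bar\kappa+\frac12|y|^2+\pi)y+\bar Ry}-\phi\big)}{m_*a^3}\Big).\label{fP}
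\end{align}

Suppose that it holds up to negligible errors, and apply Lemma \ref{lem:avg} with $U=u$ and $w=y$. By \eqref{fY}, $\mathsf e$ is negligible. By \eqref{fP} and the mean of \eqref{frho}, the averaged stress, energy and current are $R$ plus a multiple of $\Id$, $\kappa+a^2/2$, and $\phi$. The multiple of $\Id$ changes $\M$ by a gradient. Neither it nor the constant $a^2/2$ changes $\E$. The $\tau$-derivative of \eqref{frho} shows that $\{\E(\bar u,\bar R,\bar\kappa,\bar\phi)\}$ is negligible. This gives (ii), and \eqref{fpsi} gives (i).

\emph{Step 2: Approximate solution.} Say that $\mathsf X=(Y,\varrho,\psi,P)$ has \emph{size $B$} if
\[
a^{-2}Y,\ \varrho,\ \nabla\psi,\ \lambda_q^{-1}\psi=O_1(\sigma^2B),\qquad P=O_1(\sigma B).
\]
Write the system as $\mathsf X=\mathcal N(\mathsf X)$, and let $\mathsf X$ have size $1$. Using $a\Xi^2=1$ and \eqref{hyp}, we find
\[
y,\nabla y=O_1(\sigma^2a),\qquad Z,\hat Z,\pi=O_1(a^2),\qquad D_{\bar u}\bar\kappa+\bar R:\nabla\bar u+\dvg\bar\phi=O_1(a^2).
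\]
Also $D_{\bar u}\psi+\bar u=O_1(\lambda_q)$, and its gradient is
\[
(D_u+\nabla u^T)\nabla\psi+\nabla(y\cdot\nabla\psi)+\nabla\bar u=O_1(1).
\]
Since $\ell=\sigma^3$, the first three components of $\mathcal N(\mathsf X)$ have size $\sigma$.

The bracket in \eqref{fP} equals $M(P)$ plus terms of two kinds. Some are the data $R^\circ/a^2$ and $\phi/a^3$. The others are products of an $O_1(1)$ function with one of $\varrho$, $\nabla\psi$, $y/a$, $m_3-m_*$. All these terms are $O_1(\sigma^2)$. So is $P-M(P)$, which vanishes to second order at $0$. Hence $\mathcal N(\mathsf X)$ has size $\sigma$.

Now let $\mathsf X,\mathsf X'$ have size $1$, and let their difference have size $B$. For each nonlinear function $\Phi$ above, write
\[
\Phi(F)-\Phi(F')=\int_0^1\nabla\Phi\big(F'+c(F-F')\big)\,dc\,(F-F').
\]
The same bounds then show that $\mathcal N(\mathsf X)-\mathcal N(\mathsf X')$ has size $\sigma B$. Therefore the iterates $\mathsf X^i:=\mathcal N^i(0)$ have size $\sigma$, and $\mathcal N(\mathsf X^i)-\mathsf X^i$ has size $\sigma^{i+1}$. We take $\mathsf X=\mathsf X^i$ for a large fixed $i$.

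This gives (iii), except for the bound on $\partial_\tau A$. Since $\mathsf X$ is a value of $\mathcal N$, the formulas \eqref{frho} and \eqref{fpsi} give $\partial_\tau\varrho,\partial_\tau\nabla\psi=O_1(1)$. Hence $\partial_\tau A=O_1(a)$.
\end{proof}

\subsection{Perturbation of the velocity}
From now on all averages are in $s$. Let
\[
n:=A/|A|,\qquad k_j:=\nabla\xi_j,\qquad k^j:=(\Id-n\otimes n)(\nabla\xi)^{-1}e_j .
\]
These vectors are $O_1(1)$. For every $j$ and every active $m$,
\begin{equation}\label{dual}
k^j\cdot k_m=\delta_{jm},\qquad A\cdot k_m=0,\qquad A\cdot k^j=0 .
\end{equation}
With $\Theta:=\Delta_s^{-1}\theta$, define
\[
w:=\lambda^{-1}\dvg^\sharp\sum_j(A\otimes k^j-k^j\otimes A)\,\partial_{s_j}\Theta,\qquad u':=\bar u+w .
\]
By antisymmetry, $\dvg^\sharp w=0$. By \eqref{dual}, $w=A\theta+w_c$, where
\[
w_c=\lambda^{-1}\sum_j\dvg(A\otimes k^j-k^j\otimes A)\,\partial_{s_j}\Theta .
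\]
Thus $\av w=0$. Moreover $w_c,\nabla_sw_c,\nabla_s^2w_c=O(a/\lambda)$, and therefore
\begin{equation}\label{gradw}
w=O(a),\qquad\nabla^\sharp w=\lambda\sum_m\partial_{s_m}\theta\,A\otimes k_m+O(a),\qquad(\nabla^\sharp)^2w=O(a\lambda^2/\sigma).
\end{equation}

\section{Construction of the new Reynolds stress}\label{sec:stress}
Let $G$ be admissible with $\av G=0$, and put $G_j:=\partial_{s_j}\Delta_s^{-1}G$. If $G$ is scalar, set $\mathcal AG:=\sum_jG_jk^j$. If $G$ is a vector, set
\[
\mathcal AG:=\sum_j(G_j\otimes k^j+k^j\otimes G_j)-\Big(\sum_mG_m\cdot k_m\Big)\sum_jk^j\otimes k^j .
\]
In both cases, \eqref{dual} and $\partial_{s_m}G_j=\partial_{s_j}G_m$ give
\begin{equation}\label{antidiv}
\dvg^\sharp(\lambda^{-1}\mathcal AG)=G+\lambda^{-1}\dvg\mathcal AG .
\end{equation}

\begin{lemma}\label{lem:inv}
If in addition $G=O(B)$, there is an admissible vector, respectively symmetric matrix, $S$ such that $\av S=0$, $S,\nabla_sS=O(B/\lambda)$, and $\dvg^\sharp S-G$ is negligible.
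\end{lemma}
\begin{proof}
The operators $\nabla_s\Delta_s^{-1}$ and $\nabla_s^2\Delta_s^{-1}$ preserve $O(B)$. This follows from Lemma \ref{lem:calc}(c), since they commute with $\V$ and lose at most a logarithm in the supremum norm. So the last term of \eqref{antidiv} is $O(B\Xi/\lambda)$. It is admissible and has zero mean. Repeat the construction on it finitely many times.
\end{proof}

Let $F:=\bar DA+A\cdot\nabla\bar u=O(a/\ell)$. The main part of the new stress is
\[
S_0:=\frac1\lambda\Big(-\mathcal A(F\theta)+\frac1\ell\sum_j(A\otimes k^j+k^j\otimes A)\,r_j\Big).
\]
It is odd in $s$, and $S_0,\nabla_sS_0=O(a/(\lambda\ell))$.

\begin{prop}\label{prop:R}
There is an admissible symmetric matrix $R'=S_0+O(a^2/\lambda)$, with $R',\nabla_sR'=O(a/(\lambda\ell))$ and $\av{R'+w\otimes w}=\bar R$, for which the error $\mathsf e$ of Lemma \ref{lem:avg}, with $U=\bar u$ and $\pi=0$, is negligible.
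\end{prop}
\begin{proof}
By Proposition \ref{prop:mean}(i), the total derivative of $w$ along $\bar u$ is $\bar Dw$ up to a negligible term. By \eqref{scales}, $a\Xi/(\lambda\ell)\le a^2$, so
\[
\bar Dw+w\cdot\nabla\bar u=F\theta+\ell^{-1}A\,\partial_\tau\theta+O(a^2).
\]
Next, $\dvg^\sharp(\theta^2A\otimes A)=\theta^2\dvg(A\otimes A)=O(a^2)$ by \eqref{dual}. The rest of $w\otimes w$ is $O(a^2/\lambda)$, together with its $s$-gradient. Hence $\dvg^\sharp(w\otimes w)=O(a^2)$. Finally, \eqref{dual}, \eqref{antidiv} and $\dvg_sr=-\partial_\tau\theta$ give
\[
\dvg^\sharp S_0=-F\theta-\ell^{-1}A\,\partial_\tau\theta+O(a^2).
\]
Therefore $G:=\{\bar Dw+w\cdot\nabla\bar u+\dvg^\sharp(w\otimes w+S_0)\}$ is $O(a^2)$. Let $S_1$ be given by Lemma \ref{lem:inv} for $-G$, and take
\[
R':=S_0+S_1+\bar R-\av{w\otimes w}.
\]
Since $\av{\theta^2}=1$, we have $\bar R-\av{w\otimes w}=O(a^2/\lambda)$.
\end{proof}

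\section{Construction of the new current}\label{sec:current}
The work of $S_0$ on the wave could a priori be of size $a^2/\ell$. The next lemma shows that it is smaller by almost a factor $a$. This is the gain that leads to the exponent $1/3$.

\begin{lemma}\label{lem:work}
$R':\nabla^\sharp u'=O(\sigma^{-4}a^3)$.
\end{lemma}
\begin{proof}
By \eqref{scales}, $R'=O(a^3)$, while $\nabla\bar u=O(1)$. In view of \eqref{gradw} and $R'=S_0+O(a^2/\lambda)$, it remains to bound $\lambda\sum_m\partial_{s_m}\theta\,A\cdot S_0k_m$. By \eqref{dual}, this equals
\[
-(A\cdot F)\,\nabla_s\Theta\cdot\nabla_s\theta+\ell^{-1}|A|^2\,r\cdot\nabla_s\theta .
\]
The second term is $O(\sigma^{-4}a^3)$ by Lemma \ref{lem:profile}. For the first, Proposition \ref{prop:mean} and \eqref{hyp} give
\[
A\cdot F=\bar D\bar\kappa+\bar R:\nabla\bar u=\E(\bar u,\bar R,\bar\kappa,\bar\phi)-\dvg\bar\phi=O(a^3).\qedhere
\]
\end{proof}

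Define
\[
\kappa':=\bar\kappa-\tfrac12\av{|w|^2},\qquad\phi_0:=\bar\phi-\av{\tfrac12|w|^2w+R'w}.
\]
Clearly $\kappa'=O(a^2/\lambda)$. Since $S_0$ is odd and $\theta$ is even, $\av{S_0A\theta}=0$. Also $S_0w_c=O(a^3/\lambda)$ by \eqref{scales}. Hence $\phi_0=O(a^3/\lambda)$.

Let $\phi_1$ be given by Lemma \ref{lem:inv} for the scalar $-\{w\cdot\nabla\kappa'+R':\nabla^\sharp u'\}$, and put $\phi':=\phi_0+\phi_1$. By Lemma \ref{lem:work},
\[
\phi',\nabla_s\phi'=O(\sigma^{-4}a^3/\lambda).
\]
The choice of $\phi_1$ makes $\{\E(u',R',\kappa',\phi')\}$ negligible. By Lemma \ref{lem:avg}, the mean of $\E(u',R',\kappa',\phi')$ is $\E(\bar u,\bar R,\bar\kappa,\bar\phi)$ up to a negligible term. Combining this with Propositions \ref{prop:mean}(ii) and \ref{prop:R}, we conclude that
\begin{equation}\label{resid}
\M(u',R')-\M(u,R)\ \text{(modulo a gradient)}\quad\text{and}\quad\E(u',R',\kappa',\phi')+E'\quad\text{are negligible}.
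\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:wave}]
Substitute $\tau=t/\ell$ and $s=\lambda\xi$, and let $v':=v+y+w$. This field is periodic because $\lambda\lambda_q\in\Z$. The increment $y+w$ is $O(a)$, and it is the divergence of an antisymmetric matrix of size $O(a)$. Hence $v'$ is divergence-free with zero mean, and the two bounds on $v'-v$ follow on returning to the original units.

On admissible functions, the new gradient is $\nabla^\sharp$. The new advective derivative is
\[
D_u+\ell^{-1}\partial_\tau+(y+w)\cdot\nabla+\lambda\sum_{j\text{ active}}(\bar D\xi_j+w_c\cdot k_j)\,\partial_{s_j},
\]
because $A\cdot k_j=0$ for active $j$. In terms of $\V$, the coefficients of these two operators are $O(\Xi\lambda)$ and $O(\Xi/\ell)$ respectively, and $\Xi/\ell\le a\lambda$. By the pointwise estimate in Lemma \ref{lem:calc}(b), all our $O$-bounds therefore hold for the family
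\[
\V':=\{(a\lambda)^{-1}D_{u'},\ (\Xi\lambda)^{-1}\nabla\}.
\]
Since $\nabla u'=O(a\lambda)$, Lemma \ref{lem:abs} applies to $\V'$ in the original units. By \eqref{galilean} and \eqref{resid}, it gives a subsolution after corrections that we may assume to be $O(\lambda_q^{-10})$.

It remains to check the bounds of level $q+1$. In the rescaled units, $\lambda_{q+1}$, $\mu_{q+1}$ and $a_{q+1}$ become $N$, $aN$ and $a':=aN^{-\beta b}$, while $\sigma_{q+1}=\sigma^b$. By \eqref{gradw},
\[
\|\nabla u'\|_0+N^{-1}\|\nabla^2u'\|_0\lessapprox\sigma aN,
\]
which gives \eqref{I2}. By \eqref{param}, $N^{3\beta b-1}\le\sigma^{23}$. Hence
\begin{align*}
\|(R',\kappa')\|_0+N^{-1}\|\nabla(R',\kappa')\|_0&\lessapprox\sigma^{-4}a^2N^{\beta-1}\le\sigma^{19}a'^2,\\
\|\phi'\|_0+N^{-1}\|\nabla\phi'\|_0&\lessapprox\sigma^{-5}a^3N^{-1}\le\sigma^{18}a'^3,
\end{align*}
which give \eqref{I3} and \eqref{I4}. Finally, in the original units the new tuple is $O(1)$ for $\V'$, by Lemma \ref{lem:calc}(c). Each field of $\V_{q+1}$ is a field of $\V'$ multiplied by a constant at most $2\sigma$. Since $\Gamma^{n+1}(2\sigma)^n\le1$ for $n\ge1$, we obtain \eqref{I1}.
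\end{proof}

\section{Update of the noise}\label{sec:noise}
\begin{proof}[Proof of Proposition \ref{prop:noise}]
We use the original units and the family $\V_q$. Write $\mu:=\mu_q=\iota_{q+1}^{-1}$ and $\delta:=\lambda_q^{-1-9\omega}$, and note that $\delta\Xi_q^2\lambda_q\le1$.

\emph{Step 1: The increments.} Let $\bar\rho(t):=\int_{-\infty}^t(\rho^t_{q+1}-\rho^t_q)$. This kernel is bounded and supported in $[0,\iota_q]$. It has zero integral, because $\rho^t$ has zero first moment. Define
\[
\zeta:=z*\bar\rho\rho_q^x,\qquad\eta:=(z\cdot\nabla z)*\bar\rho\rho_q^x .
\]
By \eqref{data} and \eqref{param}, and since $\rho^x$ is even,
\[
\|\zeta\|_3+\|\eta\|_2+\|z_{q+1}-z_q-\partial_t\zeta\|_1+\|h_{q+1}-h_q-\partial_t\eta\|_0\le C\iota_q^{3/2-\omega}\le C\delta .
\]
The functions $\zeta,\eta$ and the coefficients of index $q$ and $q+1$ are bounded Gevrey functions of $(\mu t,\mu x)$, apart from an irrelevant additive size of $E$. As $u=O(1)$, Lemma \ref{lem:calc}(a) shows that they are tame, also when evaluated at $x+\zeta$. In particular $v=O(1)$. Since $\partial_t=D_u-u\cdot\nabla$, we get
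\[
\partial_tv=O(\mu),\qquad\partial_t\zeta,\ \partial_t\nabla\zeta,\ \partial_t\eta=O(\delta\mu).
\]
The pressure is
\begin{equation}\label{p}
p=-\Delta^{-1}\dvg\dvg(v\otimes v+R)-\Delta^{-1}\dvg(2v\cdot\nabla z_q+h_q)=O(1).
\end{equation}
Hence $\F_1=0$ gives $\|\partial_tv\|_{-1}\lessapprox1$.

\emph{Step 2: The new tuple.} Let $\Psi:=x+\zeta$, a diffeomorphism at each time. Since $\dvg\zeta=0$, we have $J:=\det\nabla\Psi=1+O(\delta^2)$. Set
\[
G:=2v\cdot\nabla\zeta+\eta,\qquad\chi:=\Delta^{-1}\dvg G,\qquad m:=\nabla\chi-G .
\]
Then $m$ is divergence-free with zero mean. Moreover $m,\nabla\chi=O(\delta)$ and $\partial_tm,\partial_t\chi=O(\delta\mu)$. Define
\[
v'\circ\Psi:=J^{-1}\nabla\Psi\,(v+m),\qquad p'\circ\Psi:=p-\partial_t\chi,\qquad(R',\kappa',\phi')\circ\Psi:=(R,\kappa,\phi).
\]
By Piola's identity, $v'$ is divergence-free, and it has zero mean. With $u':=v'+z_{q+1}$ we have
\begin{equation}\label{frame}
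v'\circ\Psi=v+O(\delta),\qquad u'\circ\Psi-\partial_t\zeta=u+O(\delta).
\end{equation}
The pull-backs of $\nabla$ and $D_{u'}$ by $\Psi$ are therefore $(\nabla\Psi)^{-T}\nabla$ and $D_u+O(\delta)\cdot\nabla$. By Lemma \ref{lem:calc}(b), the $O$-bounds transfer to the family $\V_q$ built on $u'$. The new tuple satisfies \eqref{I2}--\eqref{I4} up to a factor $\Gamma$, and $\|v'-v\|_0\lessapprox\delta\mu=\lambda_q^{-\beta-9\omega}$.

\emph{Step 3: The residuals.} Let $\F_1',\F_2'$ be the residuals of the new tuple for the coefficients $(z_{q+1},h_{q+1},E_q)$. They are tame. For any density $f$ and flux $\mathbf j$,
\begin{equation}\label{cov}
J\,(\partial_tf+\dvg\mathbf j)\circ\Psi=\partial_t(J\,f\circ\Psi)+\dvg\big(J(\nabla\Psi)^{-1}(\mathbf j\circ\Psi-(f\circ\Psi)\,\partial_t\zeta)\big).
\end{equation}
We apply this to both balance laws, use \eqref{frame}, and subtract $\F_1=0$ and $\F_2=0$. Write $\equiv$ for equality modulo terms of the form $O(\delta)+\dvg O(\delta)$. Since $\partial_t(m\cdot\nabla\zeta)=O(\delta^2\mu)$, we obtain
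\begin{align*}
J\F_1'\circ\Psi&\equiv\partial_t(m+v\cdot\nabla\zeta)-\nabla\partial_t\chi+v\cdot\nabla\partial_t\zeta+\partial_t\eta=-\partial_tv\cdot\nabla\zeta,\\
J\F_2'\circ\Psi&\equiv\partial_tO(\delta)-v\cdot\nabla\partial_t\chi+(v\otimes v+R):\nabla\partial_t\zeta+v\cdot\partial_t\eta\\
&=\partial_tO(\delta)+\partial_tv\cdot(\nabla\chi-\eta)-\partial_t(v\otimes v):\nabla\zeta+R:\nabla\partial_t\zeta .
\end{align*}
We have $\|fF\|_{-1}\le C\|f\|_1\|F\|_{-1}$. Hence the terms $\partial_tv\cdot\nabla\zeta$ and $\partial_tv\cdot\eta$ have $\|\cdot\|_{-1}$ norm $\lessapprox\delta$. Also $R:\nabla\partial_t\zeta=O(\delta\lambda_q^{24\omega})$.

For the two remaining terms, put $\gamma:=1/3+\omega$ and $\Lambda:=\lambda_q^{10\omega}$. Interpolation gives $\|v\|_\gamma\le C\Lambda$ and $\|R\|_{2\gamma}\le C\Lambda^2$. By \eqref{press}, \eqref{p} and $\F_1=0$,
\[
\|D_uv\|_{2\gamma-1}+\|\partial_tv\|_{\gamma-1}\le C\Lambda^2,\qquad\|\nabla\chi\|_\gamma\le C\delta\Lambda .
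\]
We use two product estimates:
\[
\|fF\|_{2\gamma-1}\le C\|f\|_\gamma\|F\|_{2\gamma-1},\qquad\|F\cdot\nabla\chi\|_{\gamma-1}\le C\|F\|_{\gamma-1}\|\nabla\chi\|_\gamma\quad\text{if }\dvg F=0 .
\]
Both follow from Bony's decomposition \cite[Section 2.8]{BCD}. The first uses $3\gamma>1$. In the second, the resonant part is the divergence of the resonant product of $\chi$ and $F$, whose regularities add up to $2\gamma>0$. Since
\[
\partial_t(v\otimes v)=D_uv\otimes v+v\otimes D_uv-\dvg(v\otimes v\otimes u),
\]
both remaining terms have $\|\cdot\|_{-1}$ norm at most $C\delta\Lambda^3=C\lambda_q^{-3\beta-3\omega}$.

\emph{Step 4: Conclusion.} Reading \eqref{cov} backwards, we see that $\F_1',\F_2'$ satisfy the hypotheses of Lemma \ref{lem:abs} with $B=\lambda_q^{-3\beta-3\omega}$. By \eqref{param}, $\Xi_qB\le\sigma_q^3a_q^3$ and $BT_*\le\sigma_q^3a_q^2$. So the corrections respect \eqref{I3}--\eqref{I4} up to a factor $\Gamma$. Finally, subtract $E_{q+1}-E_q$ from $\kappa'$, which replaces $E_q$ by $E_{q+1}$. This function of time is tame, and it is bounded by $C\iota_q\le C\lambda_q^{-2/3}\le\sigma_q^3a_q^2$.
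\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:calc}}
The arguments for (a) and (b) are pointwise, and do not require the fields to commute.

(a) The first two rules follow from Leibniz's formula and $(n+1)!\le2^nn!$. By Fa\`a di Bruno's formula, $V_1\cdots V_n\Phi(F)$ is a sum over the partitions $\mathcal P$ of $\{1,\dots,n\}$. The term of $\mathcal P$ is at most $B\Gamma^{n+1}c_{\mathcal P}^2$, where $c_{\mathcal P}:=|\mathcal P|!\prod_{I\in\mathcal P}|I|!$. This number counts the orderings of $\{1,\dots,n\}$ in which each block is consecutive. Hence $c_{\mathcal P}\le n!$ and $\sum_{\mathcal P}c_{\mathcal P}=2^{n-1}n!$, which proves the claim.

(b) Applying $n$ of the new operators to $F$ gives a sum of products of $n+1$ factors. The factors are derivatives of $F$ and of the coefficients, of orders $j_0,\dots,j_n$ with $\sum j_i\le n$. Give each product the weight $\prod j_i!$, which is at most $n!$. One more operator multiplies the total weight by at most $C\sum(j_i+1)\le C(2n+1)$, so the total weight is at most $C^nn!$. The sum is thus bounded by $B\Gamma^{n+1}\sum\prod j_i!^2\le B\Gamma^{n+1}C^nn!^2$.

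(c) Choose an integer $m\simeq\log\lambda_q$ such that $F=O(Be^m)$, and let $b_n:=\max\|V_1\cdots V_nF\|_0$. For $n\ge m$ the claim follows from $e^m\le e^n$. For $n\le2m$ we have $b_n\le Be^m\Gamma_1^n$ with a polylogarithmic $\Gamma_1$, after enlarging $m$ if necessary.

Let $n<m$. Restrict $V_1\cdots V_nF$ to an integral curve of $V$ of length $(e\Gamma_1)^{-1}$. Its Taylor polynomial of degree $m-1$ at the endpoint is bounded there by $b_n+B\Gamma_1^n$. Markov's inequality for polynomials then gives
\[
b_{n+1}\le2em^2\Gamma_1(b_n+B\Gamma_1^n).
\]
By induction, $b_n\le B\Gamma^{n+1}$ for $n\le m$.

(d) Write $\nabla\Delta^{-1}F(x)=\int_{\T^3}\mathcal K(x-x')F(x')\,dx'$. By interior estimates for the Green function, $|\nabla^m\mathcal K(y)|\le C^{m+1}m!\,|y|^{-2-m}$. Lift the fields to $(t,x,x')$ by
\[
\hat D:=\partial_t+u(x)\cdot\nabla_x+u(x')\cdot\nabla_{x'},\qquad\hat\nabla:=\nabla_x+\nabla_{x'} .
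\]
Since $\dvg u=0$ and $u$ is Lipschitz, applying $V$ to the integral amounts to applying $\hat V$ to the integrand. On $F(x')$, the field $\hat V$ acts as $V$.

Next, $\hat V_1\cdots\hat V_n(x-x')$ is the difference of the values of $V_1\cdots V_nx$ at $x$ and at $x'$. Since $\nabla D_u=(D_u+\nabla u^T)\nabla$, part (b) bounds the gradient of this function by $\Gamma^{n+1}n!^2$. So the difference is at most $\Gamma^{n+1}n!^2|x-x'|$. By (a),
\[
|\hat V_1\cdots\hat V_n\mathcal K(x-x')|\le\Gamma^{n+1}n!^2|x-x'|^{-2},
\]
which is integrable. Hence $\nabla\Delta^{-1}F$ is tame.

Finally, its $j$-th Littlewood--Paley block is bounded by $C\min(\|F\|_{-1},2^{-j}\|F\|_0)$. Summing in $j$ gives $\|\nabla\Delta^{-1}F\|_0\lessapprox B$, and (c) concludes the proof.\qed

\end{document}
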